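\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator*{\avg}{avg}

\title{Approximate Minimum Spanning Trees in Every Normed Space\\ in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximating the minimum spanning tree (MST) of $n$ points in an arbitrary metric space requires $\Omega(n^2)$ distance queries, and known ways around this bound need either a good prediction or a well-understood distance function. We consider points in $\R^d$ under an \emph{arbitrary norm}, given only by an evaluation oracle. We find an $O(\log\log n)$-approximate MST in expected time $O(n^{2-\delta}d^2)$, where $\delta>0$ is an absolute constant. For every fixed $\theta\in(0,2/3]$ we also obtain an $O(1/\theta)$-approximation in time $n^2d^2/2^{\Omega((\log n)^{1-\theta})}$. The same bounds hold for batched near neighbor search. Earlier subquadratic algorithms for general norms lose a factor $\exp((\log d)^{\Omega(1)})$, and $O(\log d)$ was known only when computation is not counted. Our method repeatedly squares a low-rank test for nearness and then reduces its rank. Whenever the rank reduction fails, its dual certificate is itself a strong test.
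\end{abstract}

\section{Introduction}
The minimum spanning tree of a set of points is one of the oldest tools of data analysis, in part because it encodes single-linkage clustering~\cite{gower}. Computing all pairwise distances yields the tree in quadratic time. If nothing is known about the distances beyond the triangle inequality, this cannot be improved: Indyk~\cite{indyk99} showed that every constant-factor approximation needs $\Omega(n^2)$ queries.

Veldt et al.~\cite{veldt25} asked for an algorithm that is subquadratic in time, memory and queries, that has a provable guarantee, and that is not tied to a particular distance such as the Euclidean one. Their answer assumes a predicted initial forest and completes it to a tree. The tree is a $2\gamma$-approximation~\cite{veldt26}, where $\gamma$ measures the quality of the prediction. This gives no guarantee without a good prediction, and producing one is much like solving the original problem.

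The broadest standard setting in which Indyk's argument does not apply is that of vectors under an arbitrary norm. It includes weighted and learned norms, transportation norms and the spectral norm of matrices. Here the known guarantees deteriorate with the dimension $d$. John's theorem gives a factor $O(\sqrt d)$. Andoni, Naor, Nikolov, Razenshteyn and Waingarten gave near neighbor data structures with approximation $O(\log d)$ in the cell-probe model, where computation is free~\cite{annrw-a}. They also gave time-efficient structures whose approximation is $d^{o(1)}$ but still $\exp((\log d)^{\Omega(1)})$~\cite{annrw-b}. Doubly logarithmic factors were known for $\ell_\infty$~\cite{indyk01} and, up to a polynomial, for norms invariant under permutations and sign changes of the coordinates~\cite{symmetric}.

\paragraph{The present work: gap amplification for near pairs.}
We remove the dimension from the approximation factor, for all norms at once and with no prediction. For each $2\le k\le(\log n)^{1/3}$, our algorithm finds an $O(\log\log n/\log k)$-approximate MST in expected time $O(n^{2-c_0/k^2}d^2)$, where $c_0>0$ is absolute. This has the following consequences.
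\begin{itemize}[leftmargin=10pt,itemsep=0pt]
\item \textbf{Truly subquadratic time.} With $k=2$, the factor is $O(\log\log n)$ and the time is truly subquadratic for all $d$ up to a fixed power of $n$. The factor is $O(\log d)$ whenever $d\ge\log n$, and it is exponentially smaller than $\log d$ when $d$ is polynomial in $n$.
\item \textbf{Constant factors.} With $k=(\log n)^{\theta/2}$, the factor is $O(1/\theta)$ and the time is $n^2d^2/2^{\Omega((\log n)^{1-\theta})}$. To our knowledge, this is the first constant-factor approximation for general high-dimensional norms that beats comparing all pairs by more than polylogarithmic factors.
\item \textbf{Near neighbors and predictions.} The same trade-off holds for answering $n$ near neighbor queries on $n$ points. Running our algorithm alongside forest completion gives the factor $\min\{2\gamma,O(\log\log n)\}$, which stays small however poor the prediction is.
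\end{itemize}

The proof has three steps. First, a two-player game on a random sample gives a low-rank matrix whose entries are at least $1$ on near pairs and at most $25/26$ in absolute value on almost all pairs. Second, squaring the entries $O(\log\log n)$ times makes this gap polynomial, and fast matrix multiplication can then find the large entries. Squaring also squares the rank, so the third and central step is a rank reduction. Each point tries to express its row in a small shared basis. If it fails, it obtains a new test that already has a polynomial gap and that all its neighbors pass. Each rank reduction costs an additive constant in the approximation factor.

\section{Technical Preliminaries}
\subsection{The normed MST problem}
The input is a set $\X$ of $n$ points in $\R^d$ and an oracle that evaluates a norm $\|\cdot\|$. The pair $\{x,y\}$ has weight $\|x-y\|$, and $\OPT$ is the weight of an MST. An oracle call and an arithmetic operation on reals, including a square root, each cost one step. Logarithms are to base $2$. We write $|\cdot|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix, and $\|\cdot\|_*$ for the norm dual to $\|\cdot\|$. We assume that
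\begin{equation}\label{eq:round}
|v|\le\|v\|\le 2d^2|v|\qquad\text{for all }v\in\R^d.
\end{equation}
Any norm takes this form after a linear change of variables, computable once in time polynomial in $d$ and in the logarithm of the initial distortion~\cite[Theorem 4.6.1]{gls}.

\subsection{Standard tools}
\begin{fact}[\cite{coppersmith}]\label{f:mm}
An $n\times n^{0.17}$ matrix can be multiplied by an $n^{0.17}\times n$ matrix in $O(n^2\log^2n)$ arithmetic operations.
\end{fact}

\begin{fact}[{\cite[Chapter 4]{gls}}]\label{f:gls}
(a) Consider a convex function on a product of a simplex and Euclidean balls in $\R^D$, with radii and Lipschitz constant at most $K$. Given an oracle that evaluates it to any requested accuracy, we can minimize it to additive error $1/4$ in time polynomial in $D$ and $\log K$.
(b) Under~\eqref{eq:round}, a deterministic algorithm running in time polynomial in $d$ maps each $v$ to a vector $\varphi$ with $\|\varphi\|_*\le1$ and $\ip{\varphi}{v}\ge\frac34\|v\|$.
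\end{fact}

\begin{fact}[\cite{gj,vc}]\label{f:vc}
Suppose each set in a family is specified by at most $K$ real parameters, and membership is decided by one algorithm using at most $K$ operations $+,-,\times,/$ and comparisons. Then the family has VC dimension $O(K^2)$. Consequently, with probability $1-1/n$, a random sample of size polynomial in $K$, $1/\zeta$ and $\log n$ estimates the measures of all its sets to additive error $\zeta$.
\end{fact}

The next lemma is a version of Valiant's aggregation technique~\cite{valiant}.

\begin{lemma}[Filter]\label{l:filter}
Let $f_x,f'_x\in\R^D$ for $x\in\X$, where $D\le n^{1/20}$, and let $g\le n^{1/10}$ be a positive integer. Let $K$ be the number of pairs $(x,y)$ with $|\ip{f_x}{f'_y}|\ge1/g$. In time $O(nD^2+(n/g)^2\log^2n+g^2K)$ we can list at most $g^2K$ pairs, including every pair with $\ip{f_x}{f'_y}\ge1$.
\end{lemma}
\begin{proof}
Split $\X$ into $\lceil n/g\rceil$ groups of size at most $g$. For groups $A$ and $B$,
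\[
\sum_{x\in A,\,y\in B}\ip{f_x}{f'_y}^2=\Big\langle\sum_{x\in A}f_xf_x^{\top},\ \sum_{y\in B}f'_y{f'_y}^{\top}\Big\rangle .
\]
Fact~\ref{f:mm} computes all these sums with one product. List $A\times B$ whenever its sum is at least $1$. Each listed block contains one of the $K$ pairs.
\end{proof}

We also need a sparse optimal strategy in a symmetric zero-sum game.

\begin{observation}\label{o:game}
Given an antisymmetric matrix $S$ of order at most $m$ with entries in $[-1,1]$, we can find in time polynomial in $m$ a list of $O(\log m)$ columns whose average is at most $1/40$ in every row.
\end{observation}
\begin{proof}
Let a maximizing row player use multiplicative weights~\cite{fs}. For each distribution $\pi$ she plays, $\pi^{\top}S\pi=0$, so some column gives her expected payoff at most $0$. Respond with that column. After $\nu$ rounds her average regret is $O(\sqrt{\log m/\nu})$, and this bounds the average of the chosen columns in every row.
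\end{proof}

\section{Near-Pair Covers}
\subsection{Formalizing the problem}
Call two points \emph{near} if their distance is at most $r$. A graph $G$ on $\X$ is an \emph{$(r,R)$-cover} if every near pair is joined in $G$ by a path of at most two edges, each of length at most $R$.

\begin{lemma}\label{l:mst}
Suppose that for any $r>0$ we can compute an $(r,Ar)$-cover and its edge lengths in time $T\ge n$. Then we can find a spanning tree of weight at most $6A\cdot\OPT$ in time $O(nd+T\log^2n)$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the largest distance from a fixed point of $\X$. Then $\Lambda\le\OPT$, and all distances are at most $2\Lambda$. Compute covers for $r=2^i\Lambda/n$ with $0\le i\le\lceil\log 2n\rceil$, and return an MST of their union. An edge of an optimal tree with weight $w$ is a near pair at some scale $r\le2w+\Lambda/n$. The union therefore connects its endpoints at cost at most $2A(2w+\Lambda/n)$. Summing over the optimal tree gives a connected subgraph of weight at most $2A(2\OPT+\Lambda)$.
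\end{proof}

\paragraph{Parameters.}
From now on fix $r$, and round $k$ down to a power of two, $k=2^b$. Let $q$ be the largest power of two not exceeding $\log n/(Ck^2)$, where $C$ is a large absolute constant. Set
\begin{gather*}
L=\log q-1,\qquad J=2\lfloor L/b\rfloor+1,\qquad \Delta=12Jr,\qquad g=\lceil2^{q/200}\rceil,\\
m=2^{4q},\qquad M=2^{8q},\qquad N=M^k,\qquad \eta=1/500,\qquad \varepsilon=\eta/(JN).
\end{gather*}
We will compute an $(r,\Delta+r)$-cover. Call a quantity \emph{small} if it is $2^{O(k^2q)}$ with an implied constant independent of $C$. We choose $C$ so that each small bound below is at most $n^{1/20}$. Since $q=\Omega((\log n)^{1/3})$, we may assume that $n$ is large enough for $2^q$ to exceed any fixed power of $\log n$. We may also assume $d\le2^q$, because otherwise evaluating all pairs takes time $O(n^2d)\le O(2^{-q}n^2d^2)$.

We may further assume that $\X$ has diameter at most $n^2\Delta$. To arrange this, sort each coordinate and shrink every gap longer than $2\Delta$ to length $2\Delta$. If this changes a difference $x-y$, then its norm is at least $2\Delta>\Delta+r$ both before and after. Covers are therefore unaffected, and the diameter bound follows from~\eqref{eq:round}.

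\subsection{Computing an initial test}
Draw $m$ independent uniform points of $\X$, called \emph{pivots}, and let $Z$ be the set they form. We put every pair in $Z\times\X$ into $G$. A point at distance less than $\Delta$ from a pivot is \emph{covered}. A near pair with a covered endpoint is joined through that pivot, so only pairs of uncovered points remain.

For an uncovered point $y$, let $c(y)$ be a nearest pivot. Let $\rho(y)$ be the number in $\{2^i\Delta:0\le i\le2\log n\}$ with $\rho(y)\le\|y-c(y)\|<2\rho(y)$.

For $x,z\in\X$, let $\varphi(x,z)$ be the vector that Fact~\ref{f:gls}(b) gives for $x-z$ if $x$ precedes $z$ lexicographically. Extend it by $\varphi(z,x)=-\varphi(x,z)$ and $\varphi(x,x)=0$. Define
\[
\sigma_y(x,z)=\Big\langle\varphi(x,z),\ y-\frac{x+z}{2}\Big\rangle .
\]
This quantity is antisymmetric in $x$ and $z$ and affine in $y$. It is positive when $y$ is much closer to $x$ than to $z$.

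Write $c=c(y)$ and $\rho=\rho(y)$. If $x$ and $z$ lie within $3\rho$ of $c$, then $|\sigma_y(x,z)|\le5\rho$. Apply Observation~\ref{o:game} to $\sigma_y/(5\rho)$ on the pivots within $3\rho$ of $c$, and let $w_z(y)$ be the frequency of $z$ in the resulting list. Call $x\in\X$ \emph{exceptional for $y$} if
\begin{equation}\label{eq:exc}
\|x-c\|\le3\rho\qquad\text{and}\qquad\sum_z w_z(y)\,\sigma_y(x,z)>\rho/8 .
\end{equation}
By construction, no pivot is exceptional.

\begin{lemma}\label{l:exc}
With probability at least $1-1/n$, every uncovered point has at most $2^{-3q}n$ exceptional points.
\end{lemma}
\begin{proof}
The list has a fixed length $\nu=O(q)$. Fix $y$, a scale $\rho$, and $\nu+1$ positions in the sample, one for $c$ and $\nu$ for the list. The pivots in these positions determine the set defined by~\eqref{eq:exc}. If this set has more than $2^{-3q}n$ points, the other draws all miss it with probability at most $\exp(-2^{-3q}(m-\nu-1))\le\exp(-2^{q-1})$. There are at most $n\,2^qm^{\nu+1}=n\,2^{O(q^2)}$ choices, so a union bound completes the proof.
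\end{proof}

We now express the sum in~\eqref{eq:exc} as an inner product. A \emph{block} is a triple $\beta=(c,\rho,z)$ consisting of pivots $c,z$ and a scale $\rho$ with $\|z-c\|\le3\rho$. There are at most $2^{9q}$ blocks. Let $E_0$ be the Euclidean space with one copy of $\R\times\R^d$ for each block. Each point receives a \emph{test} $h_0$ and a \emph{feature} $a_0$ in $E_0$:
\begin{align*}
h_0(y)_\beta&=w_z(y)\Big(1,\ \frac{y-c}{\rho}\Big)&&\text{if $y$ is uncovered and }(c,\rho)=(c(y),\rho(y)),\\
a_0(x)_\beta&=\frac4{13}\Big(3+\frac1\rho\Big\langle\varphi(x,z),\,c-\frac{x+z}2\Big\rangle,\ \varphi(x,z)\Big)&&\text{if }\|x-c\|\le3\rho .
\end{align*}
All other blocks are zero. The inner product $\ip{a_0(x)}{h_0(y)}$ is zero if $y$ is covered or $\|x-c(y)\|>3\rho(y)$. Otherwise it equals $\frac4{13}\big(3+\sum_zw_z(y)\sigma_y(x,z)/\rho(y)\big)$, which lies in $[-\frac8{13},\frac{32}{13}]$. Hence
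\begin{equation}\label{eq:gap}
|\ip{a_0(x)}{h_0(y)}|\le\begin{cases}32/13&\text{always},\\ 25/26&\text{unless $x$ is exceptional for $y$.}\end{cases}
\end{equation}

\subsection{Hypothetical neighbors}
The algorithm builds Euclidean spaces $E_1,\dots,E_L$. It also builds linear maps $\Phi_\ell$, of operator norm at most $N$, from symmetric matrices on $E_{\ell-1}$ to $E_\ell$. Tests evolve by the rule $h_\ell=\Phi_\ell(h_{\ell-1}h_{\ell-1}^{\top})$, apart from a truncation described later.

A point $x$ does not know its neighbors, so its feature must pass every test that a neighbor \emph{could} have. We relax this set of tests to a convex set. For an integer radius $0\le j\le J$, the program $\Pi_\ell^j(x)$ has as variables a vector $u_0=(\omega_\beta,p_\beta)_\beta\in E_0$ and symmetric matrices $H_1,\dots,H_\ell$. Writing $u_i=\Phi_i(H_i)$, its constraints are as follows.
\begin{enumerate}[label=(C\arabic*),itemsep=0pt]
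\item $\omega$ is a probability vector. The block $\beta=(c,\rho,z)$ of $u_0$ is zero unless $\|x-c\|\le2\rho+jr$ and $\|x-z\|\ge\rho-jr$.
\item $\sum_\beta\|p_\beta-\omega_\beta(x-c)/\rho\|\le jr/\Delta$.
\item For $1\le i\le\ell$, we have $|H_i|\le N$ and $H_i+j\varepsilon I\succeq u_{i-1}u_{i-1}^{\top}$.
\end{enumerate}
Let $U_\ell^j(x)$ be the set of values of $u_\ell$ over all solutions. These sets grow with $j$. Also, $h_0(x)\in U_0^0(x)$ for every uncovered $x$, since no pivot is closer to $x$ than $\rho(x)$.

\begin{observation}\label{o:nest}
If $x$ and $y$ are near and $j<J$, then every solution of $\Pi_\ell^j(x)$ is a solution of $\Pi_\ell^{j+1}(y)$.
\end{observation}
\begin{proof}
For (C1), use the triangle inequality. The left side of (C2) changes by at most $\sum_\beta\omega_\beta r/\rho\le r/\Delta$. Constraint (C3) does not involve the point.
\end{proof}

\begin{lemma}\label{l:base}
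For every $x$ and every $u_0\in U_0^J(x)$, we have $\ip{a_0(x)}{u_0}\ge1$.
\end{lemma}
\begin{proof}
We have $Jr=\Delta/12\le\rho/12$. So every nonzero block of $u_0$ satisfies $\|x-c\|\le3\rho$ and $\|x-z\|\ge\frac{11}{12}\rho$. Therefore
\begin{align*}
\tfrac{13}4\ip{a_0(x)}{u_0}
&=\sum_\beta\omega_\beta\Big(3+\frac{\ip{\varphi(x,z)}{x-z}}{2\rho}\Big)+\sum_\beta\Big\langle\varphi(x,z),\ p_\beta-\omega_\beta\frac{x-c}\rho\Big\rangle\\
&\ge3+\frac38\cdot\frac{11}{12}-\frac1{12}>\frac{13}4 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{l:oracle}
Let $x$ be uncovered, $j<J$, $\ell\ge1$ and $|a|\le M$. Suppose that $E_0,\dots,E_\ell$ have small dimension. In small time we can do one of the following:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item find a solution of $\Pi_\ell^{j+1}(x)$ with $\ip{a}{u_\ell}\le1-2\eta$;
\item certify that $\ip au>1-3\eta$ for all $u\in U_\ell^j(x)$.
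\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega$ be the domain defined by (C1) at radius $j$, together with $|p|\le4$ and $|H_i|\le N$. It is a nonempty product of a simplex and balls. It contains all solutions of $\Pi_\ell^j(x)$, because (C1) and (C2) imply $\sum_\beta\|p_\beta\|<4$. On $\Omega$, let $F$ be the maximum of the convex functions
\[
\frac\Delta r\sum_\beta\Big\|p_\beta-\omega_\beta\frac{x-c}\rho\Big\|-j,\qquad
\frac{\lambda_{\max}(u_{i-1}u_{i-1}^{\top}-H_i)}\varepsilon-j\quad(1\le i\le\ell),\qquad
\frac{\ip a{u_\ell}-(1-3\eta)}\eta .
\]
The Lipschitz constant of $F$ is small. Use Fact~\ref{f:gls}(a) to find a point within $1/4$ of the minimum, and estimate $F$ there to within $1/4$. If the estimate is at most $1/2$, then $F\le1$ at this point, which gives (a). Otherwise $\min F>0$, which gives (b).
\end{proof}

\section{Approximate Cover Algorithm}
\begin{algorithm}[t]
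\caption{\textsf{Near-Cover}}\label{alg}
\begin{algorithmic}[1]
\State Sample $Z$, set $G\gets Z\times\X$, and compute all $h_0(x)$ and $a_0(x)$.
\State Sample $Y$. Deactivate covered points, and discard the other points that violate (I4).
\For{$\ell=0,\dots,L-1$}
\If{$b$ does not divide $\ell+1$}
\State Square all tests and features.
\Else
\State Sample $\Phi_{\ell+1}$, compute the new tests, and discard points whose tests are truncated.
\State Run \textsf{Compress}$(x)$ for each active $x$, obtaining either $a_{\ell+1}(x)$ or a matrix $W_x$.
\State Add to $G$ the output of the filter on $\ip{W_x}{\psi(y)}$. Deactivate each $x$ that obtained a $W_x$.
\EndIf
\EndFor
\State Add to $G$ the output of the filter on $\ip{a_L(x)}{h_L(y)}$.
\State Add to $G$ all pairs that contain a discarded point, and return $G$.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg} summarizes the method. Points start out \emph{active}, and a deactivated point has feature zero from then on. To \emph{discard} a point means to deactivate it and compare it with all of $\X$. Tests are defined for all points, whether active or not.

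We measure how a feature behaves on typical tests using a list $Y$ of uniform samples from $\X$, drawn independently of $Z$. Its length is small and is fixed in Section~\ref{s:time}. Write $\|f\|_{Y,p}=(\avg_{y\in Y}|f(y)|^p)^{1/p}$, and set
\[
j_\ell=J-2\lfloor\ell/b\rfloor,\qquad q_\ell=q/2^\ell,\qquad \tau_0=0.97,\qquad \tau_{\ell+1}=1.01\,\tau_\ell^2 .
\]
Then $j_L=1$, $q_L=2$ and $0.97^{2^\ell}\le\tau_\ell\le0.98^{2^\ell}$. At level $\ell$, with $i=\ell\bmod b$, we maintain four invariants.
\begin{enumerate}[label=(I\arabic*),itemsep=0pt]
\item $\dim E_\ell\le N^{20\cdot2^i}$. For all $x$, $|h_\ell(x)|\le M^{2^i}$ and $|a_\ell(x)|\le M^{2^i}/2$.
\item For active $x$, $h_\ell(x)\in U_\ell^0(x)$.
\item For active $x$, $\ip{a_\ell(x)}u\ge1$ for all $u\in U_\ell^{j_\ell}(x)$.
\item For all $x$, $\|\ip{a_\ell(x)}{h_\ell(\cdot)}\|_{Y,q_\ell}\le\tau_\ell$.
\end{enumerate}
These hold at level $0$. For (I1), we have $|h_0|\le3$. Each block of $a_0$ has length at most $2+2d^2$ by~\eqref{eq:round}, so $|a_0|\le4\cdot2^{6.5q}\le M/2$. We noted (I2) above, (I3) is Lemma~\ref{l:base}, and line~2 enforces (I4).

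\subsection{Squaring and compression}
Consider the step from level $\ell$ to level $\ell+1$. Write
\[
\psi(x)=a_\ell(x)a_\ell(x)^{\top},\qquad \chi(y)=h_\ell(y)h_\ell(y)^{\top},\qquad \Phi=\Phi_{\ell+1},\qquad \tau=\tau_\ell,\qquad p=q_{\ell+1}.
\]
Since $2^i\le k/2$, invariant (I1) gives $|\psi(x)|,|\chi(y)|\le N$. Invariant (I4) gives
\begin{equation}\label{eq:moment}
\|\ip{\psi(x)}{\chi(\cdot)}\|_{Y,p}=\|\ip{a_\ell(x)}{h_\ell(\cdot)}\|_{Y,2p}^2\le\tau^2 .
\end{equation}
If $x$ is active at level $\ell$, then (I3) and (C3) show that every solution of $\Pi_{\ell+1}^{j_\ell}(x)$ satisfies
\begin{equation}\label{eq:lift}
\ip{\psi(x)}{H_{\ell+1}}\ge\ip{a_\ell(x)}{u_\ell}^2-J\varepsilon|a_\ell(x)|^2\ge1-\eta .
\end{equation}
Finally, (I2) carries over whenever $h_{\ell+1}(x)=\Phi(\chi(x))$, by taking $H_{\ell+1}=\chi(x)$.

\paragraph{Squaring.}
If $b\nmid\ell+1$, let $E_{\ell+1}$ be the space of symmetric matrices on $E_\ell$ and let $\Phi$ be the identity. Set $h_{\ell+1}=\chi$ and $a_{\ell+1}=\psi/(1-\eta)$. Here $j_{\ell+1}=j_\ell$, so (I3) follows from~\eqref{eq:lift}. Invariant (I4) follows from~\eqref{eq:moment}, and (I1) is immediate.

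\paragraph{Compression.}
If $b\mid\ell+1$, draw $s=N^{20}$ fresh uniform points $x_1,\dots,x_s\in\X$. Let $E_{\ell+1}=\R^s$ and
\[
\Phi(W)=s^{-1/2}\big(\ip W{\psi(x_1)},\dots,\ip W{\psi(x_s)}\big).
\]
This map has operator norm at most $N$. Set $h_{\ell+1}(y)=\Phi(\chi(y))$ if this vector has length at most $M$. Otherwise \emph{truncate} the test by setting $h_{\ell+1}(y)=0$, and discard $y$ if it is active.

Let $\Sigma$ be the average of $\psi(x)\otimes\psi(x)$ over $\X$, and let $\hat\Sigma$ be its average over the sample. Then $\mathbb E|\hat\Sigma-\Sigma|^2\le N^4/s$. By Markov's inequality, $|\hat\Sigma-\Sigma|\le N^{-7}$ with probability at least $1-N^{-2}$. In that case we call the sample \emph{good}, and we have
\begin{equation}\label{eq:good}
\avg_{y\in\X}\ip W{\psi(y)}^2\le|\Phi(W)|^2+N^{-3}\qquad\text{whenever }|W|\le N^2 .
\end{equation}

The following lemma is the heart of the paper. It says that a point either obtains a short feature in the new space, or obtains a strong test for its neighbors.

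\begin{lemma}\label{l:compress}
For each active $x$, a procedure \textup{\textsf{Compress}}$(x)$ runs in small time and returns one of the following.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item A feature $a_{\ell+1}(x)$ that satisfies (I1), (I3) and (I4) at level $\ell+1$.
\item A matrix $W_x$ with $\ip{W_x}{\psi(y)}\ge1$ for every $y$ that is near $x$ and active at level $\ell$. If the sample is good, then also $\avg_{y\in\X}\ip{W_x}{\psi(y)}^2\le1/M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j=j_{\ell+1}=j_\ell-2$. Call a pair $(W,\lambda)$ \emph{sound} if $|W|\le N^2$, $\lambda\le1$, and $\ip W{\psi(y)}\ge\lambda$ for every $y$ that is near $x$ and active at level $\ell$. There are two sources of sound pairs.
\begin{itemize}[leftmargin=10pt,itemsep=0pt]
\item If $H_{\ell+1}$ comes from a solution of $\Pi_{\ell+1}^{j+1}(x)$, then $(H_{\ell+1},1-\eta)$ is sound. Indeed, by Observation~\ref{o:nest} the same solution is feasible for $\Pi_{\ell+1}^{j_\ell}(y)$, so~\eqref{eq:lift} applies to $y$.
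\item Let $\xi\colon Y\to\R$ satisfy $\|\xi\|_{Y,p'}\le1$, where $1/p+1/p'=1$. Let $W=-\tau^{-2}\avg_{y'\in Y}\xi(y')\chi(y')$. Then $(W,-1)$ is sound. The inequality follows from H\"older's inequality and~\eqref{eq:moment}. The norm bound holds because $\tau^2\ge0.97^q\ge1/N$.
\end{itemize}

We run a perceptron on these pairs. Let $\alpha=\eta/N^6$ and $T=\lfloor M^2/(16\alpha)\rfloor$. Start from $a=0\in\R^s$ and repeat the following at most $T$ times.
\begin{enumerate}[itemsep=0pt]
\item Let $f(y)=\ip a{\Phi(\chi(y))}$ for $y\in Y$. If $\|f\|_{Y,p}>(1+\eta)\tau^2$, take the pair of the second kind with $\xi=(f/\|f\|_{Y,p})^{p-1}$. Since $p$ is even, $\avg_Y\xi f=\|f\|_{Y,p}$.
\item Otherwise apply Lemma~\ref{l:oracle} at level $\ell+1$ and radius $j$. If it finds a solution, take the corresponding pair of the first kind. If it certifies instead, stop and return $a_{\ell+1}(x)=a/(1-3\eta)$.
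\item With $(W,\lambda)$ the pair just taken, update $a\gets a+\alpha\Phi(W)$.
\end{enumerate}
Every pair taken satisfies $\ip a{\Phi(W)}\le\lambda-\eta$ and $|\Phi(W)|\le N^3$. So an update increases $|a|^2$ by at most
\[
2\alpha(\lambda-\eta)+\alpha^2N^6=2\alpha\lambda-\alpha\eta .
\]
After $t\le T$ updates with pairs $(W_1,\lambda_1),\dots,(W_t,\lambda_t)$, we therefore have
\begin{equation}\label{eq:perc}
0\le|a|^2\le2\alpha\sum_{i=1}^t\lambda_i-\alpha\eta t\le2\alpha T\le M^2/8 .
\end{equation}

Suppose the procedure stops in step~2. By~\eqref{eq:perc}, the returned vector has length at most $M/2$, which gives (I1). The certificate gives (I3). Step~1 gives (I4), because $(1+\eta)/(1-3\eta)<1.01$ and truncation only replaces values of $f$ by zero.

Suppose instead that all $T$ updates occur. Let $\bar W=\frac1T\sum_iW_i$, and return $W_x=(2/\eta)\bar W$. By~\eqref{eq:perc}, $\frac1T\sum_i\lambda_i\ge\eta/2$. Soundness then gives $\ip{W_x}{\psi(y)}\ge1$ for every near $y$ that is active at level $\ell$. Moreover, $|\bar W|\le N^2$ and
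\[
|\Phi(\bar W)|^2=\frac{|a|^2}{(\alpha T)^2}\le\frac2{\alpha T}\le\frac{36}{M^2}.
\]
If the sample is good, \eqref{eq:good} gives $\avg_y\ip{W_x}{\psi(y)}^2\le(2/\eta)^2\cdot37/M^2\le1/M$.

The number of iterations is small, and so is the time for each of them.
\end{proof}

This completes the construction and establishes the invariants at every level. In line~9 of Algorithm~\ref{alg}, we set $W_x=0$ for the points that did not obtain such a matrix.

\subsection{Main approximation guarantees}
\begin{theorem}\label{t:cover}
There is an absolute constant $c_0>0$ with the following property. For every norm on $\R^d$ satisfying~\eqref{eq:round}, every $r>0$ and every $2\le k\le(\log n)^{1/3}$, a Las Vegas algorithm computes an $(r,Ar)$-cover with $A=O(\log\log n/\log k)$. Its expected running time is $O(n^{2-c_0/k^2}d^2)$.
\end{theorem}
\begin{proof}
We take $A=12J+1$, so that $Ar=\Delta+r$. The running time is bounded in Section~\ref{s:time}. Here we show that $G$ is a cover for every outcome of the random choices.

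Let $x$ and $y$ be near. If one of them is covered, they are joined through a pivot. If one of them is discarded, line~11 adds the pair to $G$. So suppose that neither happens.

If one of the two points is ever deactivated, consider the first step $\ell\to\ell+1$ at which this occurs, and say that $x$ is deactivated. Then $y$ is active at level $\ell$. Lemma~\ref{l:compress}(b) gives $\ip{W_x}{\psi(y)}\ge1$, so the filter in line~9 lists the pair.

Otherwise both points are active at level $L$. By (I2) and Observation~\ref{o:nest}, $h_L(y)\in U_L^1(x)$. Since $j_L=1$, invariant (I3) gives $\ip{a_L(x)}{h_L(y)}\ge1$, so the filter in line~10 lists the pair.
\end{proof}

\begin{theorem}\label{t:mst}
Under the assumptions of Theorem~\ref{t:cover}, and after halving $c_0$, a Las Vegas algorithm finds a spanning tree of weight $O(\log\log n/\log k)\cdot\OPT$ in expected time $O(n^{2-c_0/k^2}d^2)$. In particular, it achieves:
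\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the factor $O(\log\log n)$ in time $O(n^{2-\delta}d^2)$, for an absolute constant $\delta>0$;
\item the factor $O(1/\theta)$ in time $n^2d^2/2^{\Omega((\log n)^{1-\theta})}$, for every fixed $\theta\in(0,2/3]$.
\end{enumerate}
\end{theorem}
\begin{proof}
Combine Theorem~\ref{t:cover} with Lemma~\ref{l:mst}. The factor $\log^2n$ is $O(n^{c_0/(2k^2)})$. Take $k=2$ for (a) and $k=(\log n)^{\theta/2}$ for (b).
\end{proof}

\begin{corollary}
Given $n$ data points and $n$ query points, we can do the following within the time bound of Theorem~\ref{t:cover}. For every query that has a data point within distance $r$, we report a data point within distance $O(\log\log n/\log k)\cdot r$.
\end{corollary}
\begin{proof}
Compute a cover $G$ of the union of the two sets, and regard each vertex as its own neighbor. Each vertex stores the closest data point among its neighbors in $G$. Each query returns the closest of the points stored by its neighbors. This point is within distance $2Ar$, and the extra time is $O(d|G|)$.
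\end{proof}

\subsection{Runtime analysis}\label{s:time}
All spaces have small dimension by (I1). Apart from the filters and the listed pairs, the algorithm spends a small amount of time per point at each level, which is $O(n^{1.1})$ in total. It remains to count the pairs.

\paragraph{Choosing the sample $Y$.}
Condition on $Z$, which fixes all the vectors $h_0(y)$. The later tests of $y$ are computed from $h_0(y)$ and the maps $\Phi_1,\dots,\Phi_L$ in a small number of arithmetic operations and comparisons. Treat the entries of these maps, and of a vector $a\in E_L$, as free parameters. Fact~\ref{f:vc} then applies to the sets
\begin{equation}\label{eq:sets}
\{y:\text{some test of $y$ is truncated}\}\qquad\text{and}\qquad\{y:|\ip a{h_L(y)}|\ge1/g\}.
\end{equation}
So we can give $Y$ a small length such that, with probability at least $1-1/n$, every such set has the same density in $Y$ as in $\X$, up to an additive $2^{-q}$. This holds for all parameter values at once, so it does not matter that the algorithm's choices depend on $Y$.

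Assume this event, the event of Lemma~\ref{l:exc}, and that all compression samples are good. Together these have probability at least $1-2/n-L/N^2\ge1/2$.

\paragraph{Discarded points.}
Suppose $x$ is exceptional for at most a $3^{-q}$ fraction of $Y$. By~\eqref{eq:gap},
\[
\avg_{y\in Y}|\ip{a_0(x)}{h_0(y)}|^q\le(25/26)^q+(32/39)^q\le0.97^q ,
\]
so line~2 does not discard $x$. By Lemma~\ref{l:exc} and Markov's inequality, line~2 thus discards at most $3^q2^{-3q}n\le2^{-q}n$ points.

At a compression step we have $q_\ell\ge4$, so (I4) gives
\[
\avg_{y\in Y}|\Phi(\chi(y))|^2=\frac1s\sum_{i=1}^s\avg_{y\in Y}\ip{a_\ell(x_i)}{h_\ell(y)}^4\le1 .
\]
Hence each such step truncates at most an $M^{-2}$ fraction of $Y$. By our choice of $Y$, at most $(LM^{-2}+2^{-q})n$ points of $\X$ are ever truncated. Line~11 therefore adds $O(2^{-q}n^2)$ pairs.

\paragraph{Filtered pairs.}
In line~9, Lemma~\ref{l:compress}(b) and Markov's inequality show that at most $g^2n^2/M$ entries have absolute value at least $1/g$. By Lemma~\ref{l:filter}, this line lists at most $Lg^4n^2/M$ pairs over all levels.

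In line~10 we have $q_L=2$ and $\tau_L^2\le0.98^q\le2^{-q/35}$. By (I4), for each $x$ the second set in~\eqref{eq:sets} with $a=a_L(x)$ has density at most $g^22^{-q/35}$ in $Y$. Its density in $\X$ is larger by at most $2^{-q}$. So this line lists at most
\[
g^2\big(g^22^{-q/35}+2^{-q}\big)n^2=O(2^{-q/120}n^2)
\]
pairs. The matrix products take $O(L(n/g)^2\log^2n)=O(2^{-q/120}n^2)$ time in total.

Evaluating a listed pair takes $O(d)$ steps. So with probability at least $1/2$ the algorithm finishes in time $O(2^{-q/120}n^2d)$. We restart it whenever it exceeds this budget. Since $q\ge\log n/(2Ck^2)$, Theorem~\ref{t:cover} follows with $c_0=1/(240C)$. \qed

\section{Related Work}
\paragraph{Algorithms for metric MST.}
The weight of a metric MST, as opposed to the tree itself, can be estimated in near-linear time~\cite{cs}. Forest completion~\cite{veldt25,veldt26} applies to every metric and is practical, but it depends on a prediction. Our result needs coordinates and no prediction. Near-optimal trees can be found quickly in doubling metrics~\cite{doubling}, at a cost exponential in the doubling dimension. Reductions from spanning trees and spanners to near neighbor search are standard; see~\cite{him} and the recent work~\cite{apsz}.

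\paragraph{Near neighbors in general norms.}
The data structures of~\cite{annrw-a,annrw-b} partition the data recursively, using nonlinear spectral gaps. Kush, Nikolov and Tang~\cite{knt} obtain such partitions from average distortion embeddings, with polynomial preprocessing for $\ell_p$ and for Schatten-$p$ norms with $p\le2$. These structures answer queries one at a time in time about $n^{\epsilon}$, which our algorithm does not do. In exchange for handling all queries together, we obtain a factor independent of $d$.

\paragraph{Matrix multiplication and gap amplification.}
Taking tensor powers and then aggregating by fast matrix multiplication is due to Valiant~\cite{valiant} and was developed in~\cite{kkk,acw}. Those algorithms rely on Euclidean or Hamming structure to control the rank. A constant gap in a low-rank matrix is not enough by itself, assuming the Strong Exponential Time Hypothesis~\cite{arw}. Lemma~\ref{l:compress} uses the additional fact that our tests remain valid on a larger ball, and it spends part of that radius.

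Several of our ingredients are classical. The pairwise comparisons resemble Scheff\'e tournaments~\cite{dl}, the weights $w_z(y)$ approximate a maximal lottery~\cite{fishburn}, and Lemma~\ref{l:exc} is a sample compression argument~\cite{lw}. Constraint (C3) is a standard semidefinite lift~\cite{ls}, and~\eqref{eq:perc} is the perceptron analysis~\cite{novikoff}. Alternating amplification with size reduction is reminiscent of Dinur's proof of the PCP theorem~\cite{dinur}.

\section{Conclusions and Discussion}
Every norm admits an $O(\log\log n)$-approximate MST in truly subquadratic time, for dimensions up to a fixed power of $n$. The result is theoretical: the constant $c_0$ is tiny and the algorithm relies on fast rectangular matrix multiplication. It also does not cover distances that do not come from a norm, such as edit distance.

We have not achieved a constant factor and truly subquadratic time together, and this is the main open question. The factor $\log\log n$ counts the compression steps, each of which uses two units of radius. Compressing less often gives a constant factor, but then the saving is subpolynomial. A rank reduction that uses only constant radius over all levels would settle the question. It would also be interesting to know whether the exponent can be brought close to $1$ while keeping the factor $O(\log\log n)$.

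\end{document}
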